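\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\lalg}{\mathrm{lalg}}
\newcommand{\sm}{\mathrm{sm}}
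\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\val}{\mathrm{val}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\cind}{\operatorname{c-ind}}

\begin{document}

\title{Parabolic automorphic $\sL$-invariants of polarizable representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real or CM field, and let $\pi$ be a polarizable regular algebraic cuspidal representation of $\GL_n(\A_F)$ whose component at a place $v\mid p$ is the generalized Steinberg representation of a Zelevinsky segment. We attach to $\pi$ parabolic automorphic $\sL$-invariants, one for each homological degree and each sign at infinity. If $\pi$ is non-critical at $v$ and not of even orthogonal type, we prove that every non-degenerate one equals the corresponding parabolic simple Fontaine--Mazur $\sL$-invariant. For the usual Steinberg representation in trivial weight all these conditions are automatic. This proves Gehrmann's conjecture for every polarizable representation of $\GL_n$, for every prime $p$, without the non-abelian Leopoldt conjecture and without any hypothesis on the residual Galois representation.
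\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and notation}

Let $L$ be a finite extension of $\Q_p$ and let $\rho_L$ be a regular de Rham representation of $\Gal_L$. The smooth representation attached to $\rho_L$ by the local Langlands correspondence does not see the Hodge filtration, and one would like to find this filtration on the automorphic side. The $\sL$-invariants are the first part of it to have been understood. Ding \cite{Di} treated the simple $\sL$-invariants of semistable representations with maximal monodromy. He \cite{He1,He2} extended this to all indecomposable Weil--Deligne representations, for which $\rho_L$ need not be trianguline. Both work with patched automorphic forms on definite unitary groups.

Exceptional zero formulas involve invariants of another kind. Following Darmon and Spie\ss, Gehrmann \cite{Ge} defined \emph{automorphic $\sL$-invariants} by cup products in the cohomology of $p$-arithmetic groups. A cusp form on $\GL_n$ contributes to many degrees, and often to several signs at infinity, so it has many such invariants. Gehrmann conjectured that they are independent of the degree and the sign \cite[Conjecture A]{Ge}, and they are expected to equal the Fontaine--Mazur invariants. In \cite[\S1.4]{He2}, He predicts a parabolic version of both the construction and the equality.

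Gehrmann and Rosso \cite{GR} compare the two kinds of invariants by deforming the automorphic form, mainly for groups with discrete series. For $\GL_n$ the eigenvariety does not dominate weight space, and the intermediate degrees are hard to control. Barrera Salazar, Graham and Williams \cite{BGW} prove the equality for $\GL_n$ over $\Q$ in trivial weight. They assume the non-abelian Leopoldt conjecture, the existence of a suitable tangent vector, a local non-splitting condition, that $p>2n$, and that the residual representation is irreducible and decomposed generic. They do not assume self-duality. But even for the symmetric powers of an elliptic curve their result depends on the Leopoldt conjecture once $n\geq5$.

In this paper we construct parabolic automorphic $\sL$-invariants and determine them for polarizable representations, with none of these assumptions.

\subsection{The two kinds of invariants}\label{s:setup}
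Let $F$ be a totally real or CM field, $F^+$ its maximal totally real subfield, and $c$ the generator of $\Gal(F/F^+)$. Put $\theta(g)={}^t(g^c)^{-1}$. Let $\pi$ be a cuspidal representation of $\GL_n(\A_F)$ with the infinitesimal character of an irreducible algebraic representation $V$. We assume that $\pi$ is \emph{polarizable}:
\[\pi\circ\theta\cong\pi\otimes(\mu\circ\det),\qquad \mu=\mu^+\circ N_{F/F^+},\]
where $\mu^+$ is an algebraic Hecke character with $\mu^+_w(-1)$ independent of $w\mid\infty$. Let $\rho_\pi$ be the $p$-adic Galois representation of $\pi$. We shall need the following sign condition.
\begin{itemize}
\item[(Sg)] $\mu_\infty$ is the restriction to $(F\otimes\mathbf R)^\times$ of an algebraic character.
\end{itemize}
It always holds if $F$ is imaginary. If $F$ is totally real, the sign theorem of \cite{BC} (see \cite[Theorem 2.1.1]{BLGGT}) shows that it fails only when $n$ is even and the pairing on $\rho_\pi$ is symmetric. We then say that $\pi$ is of \emph{even orthogonal type}.

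Fix $v\mid p$, and put $L=F_v$ and $\rho_L=\rho_\pi|_{\Gal_L}$. Write $n=kr$ with $k\geq2$. We assume that $\pi_v$ is the essentially square-integrable representation attached to a segment of $k$ cuspidal representations of $\GL_r(L)$. If $r=1$ then (Sg) holds, because the Steinberg parameter in even dimension carries no non-zero symmetric pairing.

Let $1\leq i\leq k-1$. If $\rho_L$ is non-critical, its parabolic simple Fontaine--Mazur invariant is a hyperplane $\sL_i(\rho_L)\subset\Hom(L^\times,E)$; see \S\ref{s:FM}. On the other side, \cite{He1} attaches to each $\psi\in\Hom(L^\times,E)$ an extension of a locally algebraic representation $\St_i$ by the locally analytic Steinberg representation $\St^{\an}\supset\St^{\lalg}=\pi_v\otimes V_v$. Let $H^v_*$ denote $v$-arithmetic homology, $\fm$ the Hecke ideal of $\pi$, and $\epsilon$ a sign at infinity (\S\ref{s:hom}). The extension gives a connecting map
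\[c_{i,\psi}:H^v_{q+1}(\St_i)^\epsilon_\fm\longrightarrow H^v_q(\St^{\an})^\epsilon_\fm .\]

\begin{dfn}
The \emph{parabolic automorphic $\sL$-invariant} $\sL_i^{q,\epsilon}(\pi)$ is the space of $\psi$ for which this map is zero. We call $(q,\epsilon)$ \emph{non-degenerate} if $H^v_q(\St^{\lalg})^\epsilon_\fm\to H^v_q(\St^{\an})^\epsilon_\fm$ is non-zero.
\end{dfn}

\subsection{Local-global compatibility}
We say that $\pi$ is \emph{non-critical at $v$} if overconvergent and classical homology agree at $\pi$; the precise statement is Definition \ref{d:nc}. For $r=1$ this is the usual condition in the theory of eigenvarieties.

\begin{thm}\label{t:main}
Assume {\rm(Sg)}, and assume that $\pi$ is non-critical at $v$. Then $\rho_L$ is non-critical, and
\[\sL_i^{q,\epsilon}(\pi)=\sL_i(\rho_L)\]
for all $i$ and all non-degenerate $(q,\epsilon)$. For the other pairs $(q,\epsilon)$, all the maps $c_{i,\psi}$ vanish.
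\end{thm}

In the setting of Gehrmann's conjecture no hypothesis is left.

\begin{cor}\label{c:Geh}
Let $\pi$ be polarizable. Suppose that $\pi_v$ is a twist of the Steinberg representation and that $\dim V_v=1$. Then $\sL_i^{q,\epsilon}(\pi)=\sL_i(\rho_L)$ for all $i$ and all $(q,\epsilon)$ with $H_q^v(\St^{\lalg})^\epsilon_\fm\neq0$. In particular, Gehrmann's conjecture holds for all polarizable representations of $\mathrm{PGL}_n$ over totally real and CM fields.
\end{cor}

For example, let $f$ be a newform of weight $2$ that is Steinberg at $p$. Its symmetric powers are cuspidal \cite{NT}, and each of their simple Fontaine--Mazur invariants is that of $f$. Hence all their automorphic $\sL$-invariants equal the $\sL$-invariant of $f$. This is the theorem of \cite[\S1.3]{BGW} with the Leopoldt conjecture removed.

We outline the proof. At infinity, $\theta$ is a Cartan involution, and it acts on the cuspidal homology of degree $q$ by $(-1)^q$ up to a Hecke operator. This alternation is the reason why twisted Lefschetz numbers detect cusp forms \cite{RS,BLS}. We apply it to overconvergent homology over a line of self-dual weights. A torsion class would contribute to two adjacent degrees with the same sign, so there is no torsion. Consequently $\pi$ moves in a family of cusp forms in every self-dual direction, and it does so in all degrees at once (Theorem \ref{t:family}). For $r>1$ this is a Bernstein family, of infinite slope. A dimension count at its classical points shows that the whole $p$-arithmetic homology is free over the family. So the tangent vector of the family lies in every automorphic $\sL$-invariant. By a Colmez--Greenberg--Stevens formula it also lies in the Fontaine--Mazur invariant.

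The passage from families to $\sL$-invariants follows \cite{GR}. Self-dual families of finite slope were constructed by Xiang \cite{Xi} with a twisted trace formula. Our construction uses no trace formula.

\subsection{Further comments}
Three things are not proved here. First, the method says nothing about non-polarizable $\pi$. Second, we show that non-criticality of $\pi$ implies that of $\rho_L$, but not the expected converse. For $r>1$ we know no numerical criterion for the former, so it remains a hypothesis, as non-criticality does in \cite{GR}. Third, we treat only the simple invariants.

\subsection{General notation}
We fix an isomorphism $\overline{\Q}_p\cong\mathbf C$ and a finite extension $E/\Q_p$, enlarged when necessary. We write $\Hom(-,E)$ for continuous additive characters, $\val$ and $|\cdot|$ for the normalized valuation and absolute value of $L$, and $\log$ for the logarithm with $\log p=0$. For $h=(h_\sigma)_{\sigma:L\to E}$ we put $x^h=\prod_\sigma\sigma(x)^{h_\sigma}$. Uniformizers correspond to geometric Frobenius elements, and the cyclotomic character has Hodge--Tate weight $1$. We write $\cR$ for the Robba ring of $L$ over $E$, and $\cR_R$ for the one over an affinoid algebra $R$.

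A \emph{disc} is a closed disc $\mathbb D$ around $0$, with coordinate $z$ and ring of functions $R$. The ring $R$ is a principal ideal domain. A subscript $y\in\mathbb D(E)$ denotes specialization at $z=y$.

\section{Parabolic Fontaine--Mazur simple $\sL$-invariants}

\subsection{Definition}\label{s:FM}
Let $W_k$ be an absolutely irreducible smooth $r$-dimensional representation of the Weil group of $L$, and put $W_j=W_k\otimes|\cdot|^{k-j}$. Let $\rho$ be a de Rham representation of $\Gal_L$ with weights $h_{\sigma,1}>\dots>h_{\sigma,n}$. Assume that its Weil--Deligne representation is $\bigoplus_jW_j$, with monodromy mapping $W_{j+1}$ isomorphically to $W_j$. Put $D=D_{\rm rig}(\rho)$.

By \cite{Be}, the subobject $W_1\oplus\dots\oplus W_i$ defines a saturated submodule $\Fil_iD$. We call $\rho$ \emph{non-critical} if $\Fil_iD$ has weights $h_{\sigma,1},\dots,h_{\sigma,ir}$ for all $i$ and $\sigma$. Assume this, and let $\Delta_j$ be the $p$-adic differential equation attached to $W_j$. There are inclusions, unique up to scalars,
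\begin{equation}\label{e:incl}
\Delta_j(x^{h_{(j-1)r+1}})\subset\gr_jD\subset\Delta_j(x^{h_{jr}}).
\end{equation}
Push out the extension $\Fil_{i+1}D/\Fil_{i-1}D$ along the second inclusion for $j=i$, and pull it back along the first for $j=i+1$. Since $\Delta_i=\Delta_{i+1}(|\cdot|)$, taking the trace gives a class
\[\xi_i\in H^1(\cR(\delta_i)),\qquad\delta_i=|x|\,x^{h_{ir}-h_{ir+1}}.\]
The cup product $H^1(\cR(\delta_i))\times\Hom(L^\times,E)\to H^2(\cR(\delta_i))\cong E$ is perfect, and the crystalline classes are those orthogonal to $\val$ (see \cite[\S3]{Di}). Put $\sL_i(\rho)=\xi_i^\perp$.

This is the invariant of \cite[\S2.5]{He2}. Indeed, the class used there maps to $\xi_i$ under the inclusion $\cR(|x|x^{h_{ir}-h_{(i+1)r}})\subset\cR(\delta_i)$, which is an isomorphism on $H^2$. The monodromy of $\xi_i$ is the trace of a non-zero scalar endomorphism of $W_i$, so $\xi_i$ is not crystalline. Hence
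\begin{equation}\label{e:split}
\Hom(L^\times,E)=\sL_i(\rho)\oplus E\cdot\val .
\end{equation}

\subsection{A Colmez--Greenberg--Stevens formula along a curve}
The next result is a version for families of the formula in \cite[\S2.6]{He2}, with non-criticality as a conclusion. The argument for that conclusion is of the kind used by Bergdall \cite{Bd}.

\begin{pro}\label{p:CGS}
Let $\rho$ be as in \S\ref{s:FM}, not assumed non-critical. Let $\rho_R$ be a deformation of $\rho$ over a disc $\mathbb D$, and let $\chi_1,\dots,\chi_k:L^\times\to R^\times$ be continuous characters that are trivial at $z=0$. Let $a_{\sigma,1}>\dots>a_{\sigma,k}$ be integers, and let $Y\subset\mathbb D$ be a set of positive integers accumulating at $0$. Suppose that for each $y\in Y$:
\begin{itemize}
\item[(a)] $\chi_{j,y}=x^{ya_j}\chi_{j,y}^{\sm}$ with $\chi_{j,y}^{\sm}$ unramified;
\item[(b)] $\rho_y$ is de Rham, with weights $h_{\sigma,m}+ya_{\sigma,\lceil m/r\rceil}$ and semisimplified Weil representation $\bigoplus_jW_j\otimes\chi_{j,y}^{\sm}$.
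\end{itemize}
Then $\rho$ is non-critical, and $\frac{d}{dz}(\chi_i/\chi_{i+1})\big|_{z=0}\in\sL_i(\rho)$ for all $i$.
\end{pro}

\begin{proof}
We may shrink $\mathbb D$ and discard finitely many $y$. Put $D_R=D_{\rm rig}(\rho_R)$. The cohomology of a $(\varphi,\Gamma)$-module $D'$ over $\cR_R$ is finite over $R$ \cite[\S4.4]{KPX}, and there are exact sequences
\[0\to H^0(D')/(z-y)\to H^0(D'_y)\to H^1(D')[z-y]\to0.\]
Since $H^0(D')$ is free, we obtain:
\begin{itemize}
\item[$(*)$] if $H^0(D'_y)\neq0$ for infinitely many $y$, then some element of $H^0(D')$ is non-zero in every fibre.
\end{itemize}

\textbf{Step 1.} Define $\eta_i:L^\times\to R^\times$ by $\eta_i=x^{h_1+\dots+h_{ir}}\prod_{j\leq i}\det(W_j)\chi_j^r$. The values of the $\chi_j$ have absolute value $1$ on $\mathbb D$. So for large $y$ the Frobenius slopes of the $W_j\otimes\chi_{j,y}^{\sm}$ are strictly monotone in $j$ and far apart. The monodromy of $\rho_y$ is then zero, and the first $i$ summands define a saturated submodule $\Fil_iD_y$.

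Its determinant is $\cR(\eta_{i,y}x^{-d})$, where each $d_\sigma$ is either $0$ or at least $y$. As $\wedge^{ir}D_y$ is \'etale, the character $\eta_{i,y}x^{-d}$ is integral on a uniformizer. This bounds $\sum_\sigma d_\sigma$ independently of $y$, so $d=0$ for large $y$. By $(*)$ there is a morphism
\[f_i:\cR_R(\eta_i)\to\wedge^{ir}D_R\]
that is non-zero in every fibre. The slopes are also strictly monotone at $z=0$. So for $y\in Y\cup\{0\}$ the determinant of the first $i$ summands occurs only once in the exterior power of the Weil representation. Hence the image of $f_{i,y}$ has saturation $\det\Fil_iD_y$.

\textbf{Step 2.} We show that the image of $f_{i,0}$ is saturated. Put $A=R/z^2$ and $D'=\wedge^{ir}D_A(\eta_i^{-1})$, and fix $\sigma$. By (b), the $\sigma$-component of the Sen operator of $D_A$ has eigenvalues $h_{\sigma,m}+a_{\sigma,\lceil m/r\rceil}z$. They are distinct modulo $z$, so this operator is diagonalizable. The Sen operator of $D'$ is therefore diagonalizable too. Its eigenvalues are $0$ and elements $-d-bz$ with $d$ and $b$ positive integers.

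Let $D^+$ be the $\sigma$-component of $D^+_{\rm dif}(D')$ at a large finite level, with its connection $\nabla$. Suppose that $f_{i,0}$ vanishes in $D^+/z$ to exact order $d>0$ in $t$. Let $Z$ be the generalized kernel of $\nabla$ on $D^+/t^{d+1}$. It is free over $A$, and so are its graded pieces for the $t$-adic filtration. Since $\rho$ is de Rham, $\nabla$ is semisimple modulo $z$. Hence $\nabla=z\nabla'$ on $Z$, for a filtered endomorphism $\nabla'$ of $Z/z$. On $\gr^d$ the eigenvalues of $\nabla'$ are among the numbers $-b$, so $\nabla'$ is invertible there. But $\nabla f_i=0$ gives $\nabla'f_{i,0}=0$, a contradiction.

Thus $\det\Fil_iD=\cR(\eta_{i,0})$ for all $i$, which means that $\rho$ is non-critical.

\textbf{Step 3.} On a closed annulus that is a fundamental domain for $\varphi$, the zero locus of $f_i$ does not meet $z=0$. It is therefore empty after shrinking $\mathbb D$. By $\varphi$-equivariance, the image of $f_i$ is then a direct summand. The Pl\"ucker and incidence relations among the $f_i$ hold at every $y\in Y$, hence over $R$. So the $f_i$ define a filtration $\Fil_\bullet D_R$ by direct summands, which specializes to the given one on $Y\cup\{0\}$.

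For $y\in Y$, the module $(\gr_jD_y)(\chi_{j,y}^{-1})$ has the same weights and the same Weil representation as $\gr_jD$. It thus admits the inclusions \eqref{e:incl}. By $(*)$ there are morphisms
\[\gr_iD_R\to\Delta_i(x^{h_{ir}}\chi_i),\qquad\Delta_{i+1}(x^{h_{ir+1}}\chi_{i+1})\to\gr_{i+1}D_R\]
that specialize to \eqref{e:incl} at $z=0$. The construction of $\xi_i$ can now be made over $R$, and it lifts $\xi_i$ to $H^1(\cR_R(\delta_i\chi_i/\chi_{i+1}))$. The obstruction to such a lift modulo $z^2$ is the cup product of $\xi_i$ with the derivative of $\chi_i/\chi_{i+1}$. This cup product therefore vanishes.
\end{proof}

\section{Parabolic automorphic $\sL$-invariants}

\subsection{Locally analytic generalized Steinberg representations}\label{s:local}
We return to the setting of \S\ref{s:setup}. Put $\bar v=cv$ and $\cV=\{v,\bar v\}$. Let $G_w=\GL_n(F_w)$ and $G=\prod_{w\in\cV}G_w$. Let $P=MN\subset G$ be the upper block triangular subgroup with blocks of size $r$, and $\overline P=M\overline N$ its opposite. A subscript $w$ denotes the factor at $w$.

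Write $V=V_\cV\otimes V^\cV$, where $V_\cV$ collects the embeddings $\sigma:F\to E$ that induce a place in $\cV$. Let $\lambda$ be the highest weight of $V$, and put $V_M=V_\cV^N$. The representation $\tau=(\pi_\cV)_N\otimes\delta_P^{-1}$ of $M$ is irreducible and cuspidal. We have
\[\tau_v=\delta_{P_v}^{-1/2}\otimes(\tau_1\boxtimes\dots\boxtimes\tau_k),\qquad\tau_j=\tau_k\otimes|\det|^{k-j}.\]
By local-global compatibility (\cite[Theorem 2.1.1]{BLGGT}, \cite{Ca}), $\rho_L$ is as in \S\ref{s:FM}, with
\[h_{\sigma,m}=\lambda_{\sigma,m}-m+1,\qquad W_j=\mathrm{rec}(\tau_j\otimes|\det|^{(1-n)/2}).\]
As $\rho_\pi$ is semisimple and $\rho_L$ is indecomposable, $\rho_\pi$ is absolutely irreducible.

Induction is unnormalized. Put
\[I^{\lalg}=(\Ind_{\overline P}^G\tau)^\infty\otimes V_\cV\ \subset\ I^{\an}=(\Ind_{\overline P}^G\tau\otimes V_M)^{\Q_p\text{-}\an},\]
and define $I_w^{\lalg}\subset I_w^{\an}$ in the same way for $G_w$. For $\Psi\in\Hom(M,E)$, twisting the inducing representation by $1+z\Psi$ modulo $z^2$ gives a self-extension $e_\Psi$ of $I^{\an}$. It is linear in $\Psi$. We use the same notation for $G_v$, and write $\Psi=\sum_j\Psi_j\circ\det_j$ on $M_v$.

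Let $*\in\{\lalg,\an\}$. Merging the blocks $i$ and $i+1$, and inducing from the irreducible subrepresentation on the merged block, gives a subrepresentation $I_{v,i}^*\subset I_v^*$. Put $\St^*=I_v^*/\sum_iI_{v,i}^*$, and let $\St_i$ be the irreducible quotient of $I_{v,i}^{\lalg}$. We use the following result of \cite{He1}, recalled in \cite[\S3.2]{He2}.

\begin{quote}
The image of $e_\Psi$ in $\Ext^1_{G_v}(I_{v,i}^{\lalg},\St^{\an})$ depends only on $\psi=\Psi_i-\Psi_{i+1}$. It comes from a unique class in $\Ext^1_{G_v}(\St_i,\St^{\an})$. For $\psi=\val$, this class comes from a non-split locally algebraic extension of $\St_i$ by $\St^{\lalg}$.
\end{quote}

This is the extension that defines $c_{i,\psi}$.

\subsection{$p$-arithmetic homology}\label{s:hom}
Let $K\subset\GL_n(\A_f^\cV)$ be a principal congruence subgroup of $c$-stable level. We choose it neat, contained in the kernel of $\mu\circ\det$, and such that $\pi^K:=(\pi_f^\cV)^K\neq0$. Let $K_\infty$ be the fixed group of $\theta$ in $\GL_n(F\otimes\mathbf R)$; it is a maximal compact subgroup. For an abstract $E[G]$-module $X$, put
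\[H_*(X)=H_*(\GL_n(F),\cC\otimes X),\qquad\cC=E[\GL_n(\A_f^\cV)/K]\otimes E[\pi_0(K_\infty)]\otimes V^\cV .\]
This is a finite sum of homology groups of $\cV$-arithmetic groups. It carries commuting actions of $\pi_0(K_\infty)$ and of the Hecke algebra $\cH$ of level $K$. A \emph{sign} is a character $\epsilon$ of $\pi_0(K_\infty)$. Let $\mathbb T\subset\cH$ be the spherical Hecke algebra away from $p$ and the level, and $\fm\subset\mathbb T$ the maximal ideal of $\pi$.

If $v=\bar v$, put $H^v_*=H_*$. If $v\neq\bar v$, put $\cP_{\bar v}=C_c^\infty(G_{\bar v}/K_{\bar v})\otimes V_{\bar v}$ for a compact open subgroup $K_{\bar v}$, and $H^v_*(X)=H_*(X\otimes\cP_{\bar v})$ for a $G_v$-module $X$. This is the $v$-arithmetic homology of level $KK_{\bar v}$.

\begin{dfn}\label{d:nc}
We say that $\pi$ is \emph{non-critical at $v$} if $H_*(I^{\lalg})_\fm\to H_*(I^{\an})_\fm$ is bijective. If $v\neq\bar v$, we also require that $H_*^v(I_v^{\lalg})_\fm\to H_*^v(I_v^{\an})_\fm$ be bijective for all $K_{\bar v}$, and likewise with $v$ and $\bar v$ exchanged.
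\end{dfn}

Let $\mathfrak g$ be the Lie algebra of $\GL_n(F\otimes\mathbf R)$, and put
\[\mathbb H^*(\pi)=\pi^K\otimes H^*(\mathfrak g,K_\infty^\circ\mathbf R_{>0};\pi_\infty\otimes V^\vee).\]
By \cite[Lemme 3.14]{Cl}, the dimension of the second factor is positive and depends only on $F$ and $n$. In its lowest degree, each sign occurs at most once.

\begin{lem}\label{l:Kun}
For finitely generated smooth representations $X$ of $G$, there is an isomorphism
\[\Hom_E\big(H_*(X\otimes V_\cV)_\fm,\mathbf C\big)\cong\Ext_G^*(X,\pi_\cV)\otimes\mathbb H^*(\pi).\]
It is natural in $X$ and compatible with connecting maps. The same holds for every regular algebraic cuspidal representation in place of $\pi$.
\end{lem}

\begin{proof}
For $J\subset G$ compact open, let $S_J=\GL_n(F)\backslash\GL_n(\A_F)/K_\infty^\circ\mathbf R_{>0}KJ$. Let $\Omega^\bullet$ be the direct limit of the de Rham complexes of the $S_J$ with coefficients in $V^\vee$. For $X=C_c^\infty(G/J)$, Shapiro's lemma and de Rham's theorem show that $\Hom_G(X,\Omega^\bullet)$ computes the dual of $H_*(X\otimes V_\cV)$, through quasi-isomorphisms natural in $X$. Every finitely generated $X$ has a resolution by finite sums of such modules. So the dual is $\Ext^*_G(X,\Omega^\bullet)$ in general.

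Harmonic cusp forms give an equivariant map of complexes $\pi_\cV\otimes\mathbb H^*(\pi)\to\Omega^\bullet$, where the source has zero differential. Cohomology decomposes according to cuspidal support \cite{Fr,FS}, and different cuspidal supports have different Hecke eigenvalues \cite{JS}. With multiplicity one, this shows that the map is a quasi-isomorphism after localization at $\fm$.
\end{proof}

\begin{lem}\label{l:smooth}
The map $H^v_*(I_{v,i}^{\lalg})_\fm\to H_*^v(\St_i)_\fm$ is surjective. The extension attached to $\val$ induces isomorphisms $H^v_{q+1}(\St_i)_\fm\to H^v_q(\St^{\lalg})_\fm$.
\end{lem}

\begin{proof}
By Lemma \ref{l:Kun}, these are statements about the groups $\Ext^*_{G_v}(-,\pi_v)$ of the underlying smooth representations. These groups are naturally the tensor product of $\wedge^*E$ with the Ext groups with fixed central character, so we consider the latter. By \cite[\S2.1]{Da}, they form a line in degree $0$ for $\St^{\lalg}$ and a line in degree $1$ for $\St_i$. This gives the second assertion. The map on $\Ext^1$ induced by $I_{v,i}^{\lalg}\to\St_i$ is injective, because $\St^{\lalg}$ is not a constituent of $I_{v,i}^{\lalg}$. This gives the first.
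\end{proof}

\subsection{Overconvergent homology}\label{s:oc}
A \emph{self-dual direction} is a family of integers $a=(a_{\sigma,j})$, indexed by the embeddings $\sigma$ above $\cV$ and by $1\leq j\leq k$, such that
\[a_{\sigma,1}>\dots>a_{\sigma,k},\qquad a_{\sigma c,j}=-a_{\sigma,k+1-j}.\]
Fix one. Over a small disc $\mathbb D$, define
\[\kappa:M\to R^\times,\qquad\kappa(m)=\exp\Big(z\sum_{\sigma,j}a_{\sigma,j}\,\sigma(\log\det m_j)\Big).\]
Let $Y\subset\mathbb D$ be the set of positive multiples of a sufficiently divisible integer. For $y\in Y\cup\{0\}$, the character $\kappa_y$ is an algebraic character times an unramified character $\kappa_y^{\sm}$. Let $V_y$ be the algebraic representation of $G$ with highest weight $(\lambda_{\sigma,m}+ya_{\sigma,\lceil m/r\rceil})$.

Let $M^1\subset M$ be generated by the compact subgroups. Let $\cB=E[M/M^1]$, a Laurent polynomial ring, and let $\fn$ be its augmentation ideal. Put $\tilde\tau=\tau\otimes\cB$ and
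\[\cI=(\Ind_{\overline P}^G\tilde\tau\otimes V_M\otimes\kappa)^{\Q_p\text{-}\an},\qquad
\cI_y^{\lalg}=(\Ind_{\overline P}^G\tilde\tau\otimes\kappa_y^{\sm})^\infty\otimes V_y\subset\cI_y .\]
Here functions locally take values in a finite free $R$-submodule. Restriction to a section of $G\to\overline P\backslash G$ shows that $\cI$ is the tensor product over $E$ of $\cB$ and a torsion-free $R$-module. In particular, Koszul complexes compute its specializations. We have $\cI_0/\fn=I^{\an}$.

Let $s\in M$ have the scalar $p^{k+1-2j}$ as its $j$-th block. Let $U$ be the automorphism of $\cI$ induced by the action of the central element $s$ on the inducing representation. It is multiplication by $\alpha[s]\in\cB$, for some $\alpha\in E^\times$.

We relate $U$ to a compact operator. Let $J\subset G$ be a deep principal congruence subgroup, and put $M_0=J\cap M$ and $N_0=J\cap N$. Since $\tau$ is cuspidal, $\tilde\tau$ is finitely generated and projective. So it is a direct summand of a finite sum of copies of $C_c^\infty(M_0\backslash M)$. Hence $\cI$ is a direct summand of a finite sum of copies of
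\[\cI'=\{f:\overline N\backslash G\to V_M\otimes\kappa\ \text{locally analytic, compactly supported, left $M_0$-equivariant}\}.\]
On $\cI'$ we have $(Uf)(g)=f(sg)$.

Let $\cA\subset\cI'$ consist of the functions that are supported on $\overline NJ$ and rigid analytic on $N_0$. It is a $J$-stable orthonormalizable Banach $R$-module. Define a compact endomorphism $s^*$ of $\cA$ by $(s^*f)(u)=f(sus^{-1})$ for $u\in N_0$. For $f\in\cA$ we have
\[Uf=\sum_{u\in N_0/sN_0s^{-1}}us\cdot s^*(u^{-1}f).\]
The spaces $us\cA$ have disjoint supports, and their sum is $J$-stable. So this formula lifts $U$ to a $G$-endomorphism of $\cind_J^G\cA$.

The next lemma replaces the resolution of principal series of Kohlhaase and Schraen \cite{KS}. Its proof is close to the geometric treatment of second adjointness in \cite{BK}.

\begin{lem}\label{l:colim}
The natural map $\varinjlim_U\cind_J^G\cA\to\cI'$ is bijective. For $y\in Y\cup\{0\}$, the same holds with $V_y\subset\cA_y$ on the left and the functions that are locally in $V_y$ on the right.
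\end{lem}

\begin{proof}
Every element of $\cI'$ is a finite sum of translates of functions $f$ that are supported on $\overline NM_0\,s^mN_0s^{-m}$ and analytic on $s^mN_0s^{-m}$, for some large $m$. For such an $f$ we have $U^mf\in s^m\cA$. This proves surjectivity.

Let $b\in\cind_J^G\cA$ lie in the sum of the $g\cA$ for $g$ in a compact set $C=CJ$. Then $U^mb$ lies in the sum of the $gs^m\cA$ for $g\in C$. It suffices to show that for large $m$ distinct cosets $gs^mJ$ give disjoint supports in $\overline N\backslash G$.

Suppose that the supports for $g,g'\in C$ meet. Then $gs^m\beta\bar u=g's^m\beta'$ for some $\beta,\beta'\in N_0M_0$ and $\bar u\in\overline N$. Conjugation by $s^m$ maps $N_0M_0$ into $J$, so $s^m\bar us^{-m}$ lies in the compact set $C^{-1}C\cap\overline N$. Conjugation by $s^{-1}$ contracts $\overline N$. So for $m$ large, depending only on $C$, we get $\bar u\in J$ and $gs^mJ=g's^mJ$. The same proof applies to $V_y$.
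\end{proof}

The representation $(\Ind_{\overline P}^G\tilde\tau)^\infty$ is finitely generated and projective. By second adjointness,
\begin{equation}\label{e:line}
\Hom_G\big((\Ind_{\overline P}^G\tilde\tau)^\infty,\pi_\cV\big)_\fn=\End_{M^1}(\tau)_\fn=E,
\end{equation}
since $M/M^1$ acts on $\End_{M^1}(\tau)$ through a finite quotient. Let $\fx=(\fm,\fn)\subset\mathbb T\otimes\cB$. Then Lemma \ref{l:Kun} shows that $H_*(\cI_0^{\lalg})_\fx$ is dual to $\mathbb H^*(\pi)$.

\begin{pro}\label{p:slope}
After shrinking $\mathbb D$, there is a monic polynomial $Q$ over $R$, with $Q(0)\in R^\times$ and $Q(U)\in(z,\fn)$, having the following properties.
\begin{itemize}
\item[(1)] $H_*(\cI)$ is the direct sum of a finite $R$-module $H_*(\cI)^Q$ killed by $Q(U)$ and a module on which $Q(U)$ is bijective. The first summand commutes with further shrinking. There are similar decompositions for $\cI_y$, $\cI_y^{\lalg}$ and their quotient.
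\item[(2)] For all large $y\in Y$, the map $H_*(\cI_y^{\lalg})^Q\to H_*(\cI_y)^Q$ is bijective.
\item[(3)] If $\pi$ is non-critical at $v$, the map $H_*(\cI_0^{\lalg})_\fx\to H_*(\cI_0)^Q_\fx$ is bijective.
\end{itemize}
\end{pro}

\begin{proof}
The group $H_*(\cind_J^G\cA)$ is the homology of $S_J$ with coefficients in $\cA\otimes V^\cV$. As in \cite[\S\S2--3]{Ha}, it is computed by a bounded complex of finite sums of copies of $\cA$. On this complex $U$ is represented by matrices whose entries are linear combinations of operators $js^*j'$ with $j,j'\in J$. These operators are compact.

Choose a slope decomposition near $z=0$ that includes the slope of $\alpha$, and let $Q$ be the characteristic polynomial of $U$ on its finite part. Since $H_*(\cI_0^{\lalg})_\fx\neq0$, the number $\alpha$ is a root of $Q$ at $z=0$. By Lemma \ref{l:colim} the decomposition passes to $\cI'$, and then to the summand $\cI$. This proves (1).

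Grade the polynomial functions on $N$ by giving the block $(j,j')$ the degree $j'-j$. Then $s^*$ acts in degree $d$ by $p^{2d}$. The quotient of the $V_M$-valued polynomials by $V_y$ is dual to the maximal submodule of a generalized Verma module. That submodule is generated in the degrees
\[\lambda_{\sigma,jr}-\lambda_{\sigma,jr+1}+y(a_{\sigma,j}-a_{\sigma,j+1})+1>y.\]
So $s^*$ has norm at most $p^{-2y}$ on $\cA_y/V_y$. For large $y$, the operator $Q(U)$ is therefore invertible on the complex with coefficients in $\cA_y/V_y$. This proves (2).

For (3), put $Z=\cI_0/\cI_0^{\lalg}$. The Koszul complex gives a spectral sequence
\[\Tor^\cB_d(H_q(Z)^Q,E)\Rightarrow H_{d+q}(I^{\an}/I^{\lalg}).\]
If $q$ were minimal with $H_q(Z)^Q_\fx\neq0$, Nakayama's lemma would give $H_q(I^{\an}/I^{\lalg})_\fm\neq0$. This is excluded by non-criticality.
\end{proof}

\section{Local-global compatibility}

Until \S\ref{s:par}, we assume (Sg) and that $\pi$ is non-critical at $v$.

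\subsection{The Cartan involution}\label{s:theta}
Let $\theta'$ be the composite of $\theta$ with conjugation by the antidiagonal permutation matrix. It preserves $P$, $\overline P$ and $M$, and it fixes $s$. We have $\kappa\circ\theta'=\kappa$ because $a$ is self-dual.

Let $\mu_{\rm alg}$ be the algebraic character in (Sg). Omitting $\det$ from the notation, the polarization gives
\[V\circ\theta\cong V\otimes\mu_{\rm alg},\qquad\tau\circ\theta'\cong\tau\otimes\mu_\cV .\]
As $\theta$ and $\theta'$ differ by an inner automorphism, $\cI\circ\theta$ is isomorphic to the twist of $\cI$ by $\mu_\cV$ and the $\cV$-part of $\mu_{\rm alg}$. In the same way, by our choice of $K$, the module $\cC\circ\theta$ is the twist of $\cC$ by the remaining factors of $\mu_f\mu_{\rm alg}$. The character $\mu_f\mu_{\rm alg}$ is trivial on $F^\times$. We thus have an isomorphism of $\GL_n(F)$-modules
\[(\cC\otimes\cI)\circ\theta\cong\cC\otimes\cI .\]
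It induces an $R$-linear automorphism $\Theta$ of $H_*(\cI)$, and compatible automorphisms for the specializations of $\cI$. The operator $\Theta$ commutes with $U$. It is semilinear for an automorphism of $\mathbb T\otimes\cB$ that fixes $\fx$.

\begin{lem}\label{l:sign}
There is $T\in\cH$ such that $T\Theta$ acts on $H_q(\cI_0^{\lalg})_\fx$ by $(-1)^q$ for all $q$.
\end{lem}

\begin{proof}
By multiplicity one, pullback by $\theta$ followed by the twist by $\mu^{-1}$ preserves the space of cusp forms of $\pi$. By Schur's lemma it acts there as a tensor product of local intertwining operators. So under Lemma \ref{l:Kun}, $\Theta$ is dual to a tensor product of three operators. The first is a scalar, by \eqref{e:line}. The second is an automorphism of $\pi^K$.

To describe the third, write $\mathfrak g=\mathfrak k\oplus\mathbf R\oplus\mathfrak p$ with $\theta=-1$ on $\mathfrak p$. The third operator is induced by
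\[\omega\mapsto\Phi\circ\omega\circ\theta\quad\text{on}\quad\Hom_{K_\infty^\circ}(\wedge^q\mathfrak p,\pi_\infty\otimes V^\vee),\]
where $\Phi$ is an automorphism of $\pi_\infty\otimes V^\vee$ that intertwines the action of $g$ with that of $\theta(g)$. No twist appears here, by (Sg). In particular $\Phi$ commutes with $K_\infty$.

The images of all the maps $\omega$, in all degrees, span a single irreducible representation of $K_\infty$. This is the computation of \cite[\S5]{VZ}, applied at each infinite place; at a real place with $n$ even, it gives two distinct $\mathrm{SO}(n)$-types that are exchanged by $\mathrm O(n)$. So $\Phi$ is a scalar on this span, and the third operator is $(-1)^q$ times a non-zero scalar independent of $q$.

Finally, $\cH$ surjects onto $\End(\pi^K)$. So we can choose $T$ to cancel the second operator and the scalars.
\end{proof}

The image of $R\otimes\mathbb T\otimes\cB$ in $\End_R(H_*(\cI)^Q)$ is finite over $R$, and the local ring of $\mathbb D$ at $0$ is henselian. So after shrinking $\mathbb D$, this image has a direct factor whose only point over $z=0$ is $\fx$. Choose $e\in R\otimes\mathbb T\otimes\cB$ lifting its idempotent, and put
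\[\cN_q=H_q(\cI)^Q[1/e],\qquad\cN=\bigoplus_q\cN_q .\]

\begin{pro}\label{p:free}
After shrinking $\mathbb D$, the module $\cN$ is free over $R$. Moreover $\cN/z=H_*(\cI_0^{\lalg})_\fx$, and $\cN/(z-y)=H_*(\cI_y^{\lalg})^Q[1/e]$ for large $y\in Y$.
\end{pro}

\begin{proof}
For $y\in Y\cup\{0\}$ we have exact sequences
\[0\to\cN_q/(z-y)\to H_q(\cI_y)^Q[1/e]\to\cN_{q-1}[z-y]\to0 .\]
For $y=0$ the middle term is $H_q(\cI_0^{\lalg})_\fx$, by Proposition \ref{p:slope}(3).

The operator $T\Theta$ preserves $\cN_q\otimes_RE[[z]]$, which is the $\fx$-part of $H_q(\cI)^Q\otimes_RE[[z]]$. By Lemma \ref{l:sign} it acts on $\cN_q/z$ by $(-1)^q$. By Nakayama's lemma, $T\Theta+(-1)^q$ is then an automorphism of $\cN_q\otimes_RE[[z]]$. On the other hand, this operator kills $\cN_q[z]$, which is a quotient of $H_{q+1}(\cI_0^{\lalg})_\fx$. Hence $\cN_q[z]=0$, and $\cN$ is free near $0$. The remaining assertions follow from the exact sequence and Proposition \ref{p:slope}(2).
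\end{proof}

\subsection{Self-dual Bernstein families}

\begin{thm}\label{t:family}
After shrinking $\mathbb D$, the algebra $\mathbb T\otimes\cB$ acts on $\cN$ through a single homomorphism $\phi:\mathbb T\otimes\cB\to R$. Let $\chi:M\to R^\times$ be the product of $\kappa$ and the unramified character defined by $\phi|_\cB$. For all large $y\in Y$, the system $\phi_y|_{\mathbb T}$ comes from a polarizable cuspidal representation $\pi_y$ of weight $V_y\otimes V^\cV$. Its component at $\cV$ is a quotient of $(\Ind_{\overline P}^G\tau\otimes\chi_y^{\sm})^\infty$, where $\chi_y^{\sm}$ is the unramified factor of $\chi_y$. The Galois representations of the $\pi_y$ are the specializations of a deformation $\rho_R$ of $\rho_\pi$.
\end{thm}

\begin{proof}
\textbf{Step 1.} Let $q_0$ be the lowest degree in $\mathbb H^*(\pi)$, and $\epsilon$ a sign that occurs there. Then $\cN_{q_0}^\epsilon/z$ is dual to $\pi^K$, so it is absolutely irreducible over $\cH$. After shrinking $\mathbb D$, the algebra $R\otimes\cH$ surjects onto $\End_R(\cN_{q_0}^\epsilon)$. As $\mathbb T\otimes\cB$ commutes with $\cH$, it acts on $\cN_{q_0}^\epsilon$ through a homomorphism $\phi$ to $R$.

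\textbf{Step 2.} For large $y$, Proposition \ref{p:free} shows that $\phi_y|_{\mathbb T}$ occurs in classical cohomology. By \cite{Fr,FS} it comes from an isobaric sum of cuspidal representations that are regular algebraic up to twist. By \cite{HLTT} it therefore has a Galois representation, which is reducible if the sum has more than one term (compare the proof of \cite[Theorem 2.4.10]{ACC}).

The integral Hecke operators away from $p$ act on homology with coefficients in a lattice, so $\phi$ sends them to power-bounded functions. On a smaller disc these generate a relatively compact subring. By \cite[Proposition 7.1.1]{Ch}, the traces of the Galois representations interpolate to a continuous pseudocharacter with values in $R$. At $z=0$ it is the trace of the absolutely irreducible representation $\rho_\pi$. By \cite{Ro}, after shrinking $\mathbb D$ it is the trace of a representation $\rho_R$ with absolutely irreducible fibres. So $\phi_y|_{\mathbb T}$ comes from a cuspidal representation $\pi_y$. Lemma \ref{l:Kun} gives the assertion about its component at $\cV$.

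\textbf{Step 3.} The irreducible $\cH$-module $\cN_{q_0}^\epsilon/(z-y)$ is dual to $\pi_y^K$. Hence $\dim\pi_y^K=\dim\pi^K$, and
\[\dim\mathbb H^*(\pi_y)=\dim\mathbb H^*(\pi)=\operatorname{rank}\cN .\]
By Lemma \ref{l:Kun}, the $\phi_y$-eigenspace of $H_*(\cI_y^{\lalg})$ has dimension at least $\dim\mathbb H^*(\pi_y)$. On this eigenspace $Q(U)=0$ and $e=1$, so it lies in $\cN/(z-y)$. It is therefore all of $\cN/(z-y)$. This holds for infinitely many $y$, so $\mathbb T\otimes\cB$ acts on the whole of $\cN$ through $\phi$.

Finally, $\Theta$ is a semilinear automorphism of $\cN\otimes_RE[[z]]$, so $\phi$ is invariant under the corresponding automorphism of $\mathbb T$. Strong multiplicity one gives $\pi_y\circ\theta\cong\pi_y\otimes\mu$.
\end{proof}

The character $\chi$ is trivial at $z=0$. Put $\Psi^{(a)}=\frac{d\chi}{dz}\big|_{z=0}\in\Hom(M,E)$.

\begin{pro}\label{p:Bock}
The connecting map $H_{q+1}(I^{\an})_\fm\to H_q(I^{\an})_\fm$ of the extension $e_{\Psi^{(a)}}$ is zero for all $q$.
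\end{pro}

\begin{proof}
Let $I_\chi=\cI\otimes_{R\otimes\cB,\phi}R$. This is the induction of $\tau\otimes V_M\otimes\chi$, and $I_\chi/z^2$ is the extension $e_{\Psi^{(a)}}$. Consider the Koszul spectral sequence
\[E^2_{d,q}=\Tor_d^{R\otimes\cB}(H_q(\cI),R)[1/e]\ \Rightarrow\ H_{d+q}(I_\chi)[1/e].\]
Since $\phi$ kills $Q(U)$, only $H_q(\cI)^Q$ contributes. By Theorem \ref{t:family} we get $E^2_{d,q}=\cN_q\otimes\wedge^dR^m$, where $m$ is the rank of $M/M^1$. This is a free $R$-module.

For large $y$, its reduction modulo $z-y$ is the corresponding term of the spectral sequence for $\cI_y$. By Proposition \ref{p:slope}(2), that spectral sequence is isomorphic to the one for $\cI_y^{\lalg}$. We claim that the latter degenerates.

Indeed, it is a direct summand of the $\pi_y$-part of the Koszul spectral sequence for $\cI_y^{\lalg}$. The smooth factor $X$ of $\cI_y^{\lalg}$ is projective. So the Koszul cohomology of $\Hom_G(X,\pi_{y,\cV})$ is
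\[\Ext_G^*\big((\Ind_{\overline P}^G\tau\otimes\chi_y^{\sm})^\infty,\pi_{y,\cV}\big).\]
By Lemma \ref{l:Kun}, the $E^2$-term and the abutment of the $\pi_y$-part are both dual to the tensor product of this space with $\mathbb H^*(\pi_y)$. They have the same dimension, which proves the claim.

By induction on the page, each differential over $R$ is a map of free modules that vanishes at infinitely many points. It is therefore zero. Thus $H_*(I_\chi)[1/e]$ is free over $R$, and so it surjects onto $H_*(I^{\an})[1/e]$. This surjection factors through the homology of $I_\chi/z^2$. Hence the connecting map vanishes after inverting $e$, and a fortiori after localizing at $\fm$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
\textbf{(a)} Fix a self-dual direction $a$. By local-global compatibility for the $\pi_y$, Proposition \ref{p:CGS} applies to $\rho_R|_{\Gal_L}$ and to the components $\chi_j$ of $\chi$ at $v$. So $\rho_L$ is non-critical, and
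\[\psi^{(a)}:=\Psi^{(a)}_{v,i}-\Psi^{(a)}_{v,i+1}\in\sL_i(\rho_L).\]
By the definition of $\kappa$,
\begin{equation}\label{e:psi}
\psi^{(a)}\equiv\sum_{\sigma:L\to E}(a_{\sigma,i}-a_{\sigma,i+1})\,\sigma\circ\log\pmod{E\cdot\val}.
\end{equation}

\textbf{(b)} We show that $c_{i,\psi^{(a)}}=0$ in all degrees. Put $X=I_{v,i}^{\lalg}$. By Lemma \ref{l:smooth}, it suffices to show that the extension attached to $\Psi^{(a)}_v$ induces the zero map
\begin{equation}\label{e:conn}
H^v_{q+1}(X)_\fm\to H^v_q(I_v^{\an}/X)_\fm .
\end{equation}
If $v=\bar v$, this follows at once from Proposition \ref{p:Bock}.

Suppose that $v\neq\bar v$. Pull back $e_{\Psi^{(a)}}$ to $X\otimes I_{\bar v}^{\lalg}$, and push it out to $Z=I^{\an}/(X\otimes I_{\bar v}^{\an})$. The contribution of $\Psi^{(a)}_{\bar v}$ vanishes, since it comes from a self-extension of $X\otimes I_{\bar v}^{\an}$. So Proposition \ref{p:Bock} shows that the composite
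\[H_{q+1}(X\otimes I_{\bar v}^{\lalg})_\fm\to H_q\big((I_v^{\an}/X)\otimes I_{\bar v}^{\lalg}\big)_\fm\to H_q(Z)_\fm\]
is zero, where the first map is defined by $\Psi_v^{(a)}$.

By taking resolutions, the one-place conditions of Definition \ref{d:nc} remain true with $I_{\bar v}^{\lalg}$ in place of $\cP_{\bar v}$, and with $X$ in place of $\cP_v$. The five lemma then shows that the second map is bijective. So the first map is zero.

It remains to replace $I_{\bar v}^{\lalg}$ by $\cP_{\bar v}$. By non-criticality, the targets do not change if we replace $I_v^{\an}$ by $I_v^{\lalg}$. Every $K_{\bar v}$-fixed vector of $\pi_{\bar v}$ lifts to the smooth induction. So by Lemma \ref{l:Kun}, the maps $\cP_{\bar v}\to I_{\bar v}^{\lalg}$ are jointly injective on $H_q((I_v^{\lalg}/X)\otimes\cP_{\bar v})_\fm$. Hence \eqref{e:conn} is zero.

\textbf{(c)} We show that $c_{i,\psi}=0$ for all $\psi\in\sL_i(\rho_L)$. Up to scaling, the only conditions on the integers $b_{\sigma,j}=a_{\sigma,j}-a_{\sigma,j+1}$ are positivity and $b_{\sigma c,j}=b_{\sigma,k-j}$. So by \eqref{e:split} and \eqref{e:psi}, the $\psi^{(a)}$ span $\sL_i(\rho_L)$, except when $c\neq1$, $v=\bar v$ and $2i=k$. In that case they span its $c$-invariant part, and we argue as follows.

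Duality exchanges $\sL_i$ with $\sL_{k-i}=\sL_i$, and twisting by a character does not change these spaces. The polarization therefore shows that $\sL_i(\rho_L)$ is stable under $c$. So it suffices to prove that $c_{i,\psi}=c_{i,\psi\circ c}$ for all $\psi$.

The construction of \S\ref{s:theta} defines $\Theta$ on the homology of $\St_i$, $\St^{\lalg}$ and $\St^{\an}$. It transforms $e_\Psi$ into $e_{\Psi\circ\theta'}$, and so
\[T\Theta\circ c_{i,\psi}=c_{i,\psi\circ c}\circ T\Theta .\]
The algebra $\Ext^*_G(\pi_v,\pi_v)$ is the exterior algebra on $\val\circ\det$, and $\theta$ acts on this generator by $-1$. As in Lemma \ref{l:sign}, it follows that $T\Theta$ is a non-zero scalar on $H_q(\St^{\lalg})_\fm$. Since $\val\circ c=\val$, Lemma \ref{l:smooth} shows that $T\Theta$ is the same scalar on $H_{q+1}(\St_i)_\fm$.

By Lemma \ref{l:smooth} again, the image of $c_{i,\psi}$ lies in the image of $H_q(I^{\an})_\fm=H_q(I^{\lalg})_\fm$. It therefore lies in the image of $H_q(\St^{\lalg})_\fm$. The displayed identity now gives $c_{i,\psi}=c_{i,\psi\circ c}$.

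\textbf{(d)} By \eqref{e:split}, any $\psi$ can be written as $\psi_0+b\cdot\val$ with $\psi_0\in\sL_i(\rho_L)$ and $b\in E$. Then $c_{i,\psi}=b\,c_{i,\val}$. By Lemma \ref{l:smooth}, the map $c_{i,\val}$ is non-zero exactly for the non-degenerate pairs $(q,\epsilon)$. This proves the theorem. \qed

\subsection{Proof of Corollary \ref{c:Geh}}\label{s:par}
Here $r=1$, so (Sg) holds. By the polarization, $V_{\bar v}$ is also one-dimensional. The module $\cC$ has a $\GL_n(F)$-stable lattice, since the level is compact at the $p$-adic places outside $\cV$. The same is true for the module that defines $H^v_*$.

We first check non-criticality. The character $\tau\otimes V_M$ factors through the determinant of $G$, and $\det s=1$. So $\alpha=1$. Take the induced norm on $\cA_0/V_\cV$, the quotient by the constant functions on $N_0$. Its unit ball is $J$-stable, and $s^*$ is divisible by $p$ on it. Thus $U$ is divisible by $p$ on the corresponding complex of $p$-adically complete modules, and $U-1$ is invertible there. By Lemma \ref{l:colim}, $U-1$ is bijective on $H_*(\cI_0/\cI_0^{\lalg})$. As $U-1\in\fn$, we get $H_*(I^{\an}/I^{\lalg})=0$. The same argument with $G_v$ or $G_{\bar v}$ in place of $G$ gives the one-place conditions.

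Next we check non-degeneracy, by the automatic continuity argument of \cite{Ge}. The representation $\St^{\lalg}$ is the twist of the smooth Steinberg representation by a character. This character is $p$-adically unitary, because its $n$-th power is a local component of the $p$-adic avatar of the central character of $\pi$. Let $\St^\circ$ be the standard lattice.

The compactly supported cochains of the building resolve $\St^\circ$ by compact inductions of characters of stabilizers of simplices \cite{BS}. So the integral homology with coefficients in $\St^\circ$ is finitely generated. The $v$-arithmetic groups are of type $\mathrm{FP}_\infty$ \cite{BS}, so this homology does not change when $\St^\circ$ is replaced by its $p$-adic completion $\widehat\St{}^\circ$. The inclusion $\St^{\lalg}\to\widehat\St{}^\circ[1/p]$ factors through $\St^{\an}$. Hence $H_*^v(\St^{\lalg})\to H_*^v(\St^{\an})$ is injective, and Theorem \ref{t:main} gives the first assertion.

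Finally, Gehrmann uses cohomology, continuous duals and the group $\mathrm{PGL}_n$. His cohomology groups map to the duals of our homology groups, compatibly with connecting maps. For the smooth representation $\St_i$ this map is injective. Indeed, up to finite index, a $v$-arithmetic subgroup of $\GL_n(F)$ is the product of its centre and its image in $\mathrm{PGL}_n(F)$. So each of his invariants contains the hyperplane $\sL_i(\rho_L)$. By \cite{Ge} none of them contains $\val$. They are therefore all equal to $\sL_i(\rho_L)$. \qed

\end{document}
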